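# Regularity of integral Brakke flows without the unit density hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every time slice of an $m$-dimensional integral Brakke flow, in any codimension and with any multiplicity, is a smooth embedded submanifold outside a closed set of Hausdorff dimension at most $m-1$. The bound is sharp. We also show that, without unit density, almost everywhere regularity in space-time neighbourhoods is false.

## 1. Introduction

An *integral Brakke flow* in an open set $U\subset\mathbb R^{m+n}$ is a family of Radon measures $(\mu_t)_{a<t<b}$ with two properties. For almost every $t$, $\mu_t$ is the weight of an integral $m$-varifold, whose mean curvature $h$ lies in $L^2_{\rm loc}(\mu_t\,dt)$. For all test functions $\Phi\ge0$ and $t_1<t_2$,
$$\mu_t(\Phi)\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int(\partial_t\Phi+\nabla\Phi\cdot h-\Phi|h|^2)\,d\mu_t\,dt.\tag{1.1}$$
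Let $\Theta$ be the Gaussian density and $M_t=\{\Theta(\cdot,t)>0\}$ the time slice of the space-time support. The left limit $\mu_{t-}$ always exists, and equals $\mu_t$ for all but countably many $t$.

**Previous results.** Brakke's partial regularity theorem [B] was completed by Kasai–Tonegawa [KT] and Tonegawa [T]. It assumes *unit density*, and concludes that for almost every $t$ the flow is smooth in a space-time neighbourhood of $\mathcal H^m$-almost every point. Stuvard–Tonegawa [ST] proved the end-time version of the underlying local theorem. Stronger results hold for special flows in which higher multiplicity can be excluded, such as those of Bamler–Kleiner [BK].

For general integral flows, the best results I know are rectifiability theorems. Almost every slice is $C^2$-rectifiable (Menne [M2]). The support is parabolically rectifiable, with a unique planar tangent flow almost everywhere (Liu–Workman [LW]).

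For stationary varifolds, Brena–De Lellis–Franceschini [BDF] proved $C^\infty$-rectifiability. Two recent preprints of OpenAI prove almost everywhere regularity [O1] and the dimension bound $m-1$ [O2].

**New results.**

**Theorem A.** *Let $(\mu_t)$ be an integral Brakke flow. For every $t\in(a,b)$ there is a relatively closed set $S_t\subset M_t$ with $\dim_{\mathcal H}S_t\le m-1$ such that:*

1. *$M_t\setminus S_t$ is a smooth embedded $m$-manifold on which $\Theta(\cdot,t)$ is a locally constant integer, and $\mu_{t-}=\Theta\,\mathcal H^m\llcorner M_t$.*
2. *Near each point of $M_t\setminus S_t$ there is a smooth family $(\Sigma_s)_{s\le t}$ with $\Sigma_t=M_t$, whose normal velocity at time $t$ is its mean curvature, such that $M_s$ lies within $O(|t-s|^J)$ of $\Sigma_s$ for every $J$.*

Two static planes crossing along an $(m-1)$-plane show that the bound is sharp. The static case of Theorem A is the theorem of [O2], which we do not use. The theorem also shows that every self-shrinking integral varifold is smooth outside a set of dimension at most $m-1$.

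The restriction to time slices is necessary.

**Theorem B.** *For all $m,n\ge1$ there is an integral Brakke flow in $\{|x_1|<1\}$, and a set of times of positive measure, such that at these times the space-time support is not a manifold near any point of $M_t\neq\emptyset$.*

**Method.** In [T] the flow is compared with caloric polynomials. We compare it with smooth flows, in the spirit of [BDF], and linearise Brakke's inequality to second order (§4). Points of infinite-order contact are regular, by a Carleman estimate (§5). The remaining points form a set of dimension at most $m-1$ (§6).

Both steps need a one-sided comparison of area and tilt (§§2–3). Such a *signed excess inequality* was introduced in [O1] for stationary varifolds. The proof there uses induction on multiplicity and pointwise height bounds, and the latter fail when $h$ is only in $L^2$. Our proof shares with it the use of heat extensions, a truncated height moment and a packing argument. It replaces the induction by Proposition 2.2. The measure-valued limit in §6 is a parabolic counterpart of that in [O2].

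**Standard facts.** Put $G_t(x)=(4\pi t)^{-m/2}e^{-|x|^2/4t}$. We use:

- the perpendicularity of $h$ [B], and the compactness theorems for integral varifolds [A1] and flows [I];
- Huisken's monotonicity formula, in localised and weighted form [E]. It gives local bounds $\mu_t(B_r)\le Cr^m$. The localised Gaussian ratios decrease to $\Theta$, which is at least $1$ on the support and is upper semicontinuous under convergence of flows;
- cone splitting [W]. A flow on $t<0$ that is self-similar about $m+1$ affinely independent points at time $0$ is a static plane with integer multiplicity.

Constants may depend on $m$, $n$, the multiplicity $Q$ and the area ratio bound. In compactness arguments we pass to subsequences freely and omit the index. Auxiliary notation is local to each section.

## 2. Almost horizontal varifolds

Write $z=(x,y)\in\mathbb R^m\times\mathbb R^n$, $\pi(z)=x$ and $C_r(x)=B_r(x)\times\mathbb R^n$. Fix an integer $Q\ge1$. In §§2–3, $\mu$ is the weight of an integral varifold of finite mass in a cylinder, with tangent projection $P$ and $h\in L^2$. Let $\Pi$ be the horizontal projection, and define the tilt $\gamma$ by $\gamma^2=\operatorname{tr}(P\Pi^\perp)$. Put
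$$T=\pi_\#(\Pi P^\perp\Pi\,\mu),\quad D=\operatorname{tr}T=\pi_\#(\gamma^2\mu),\quad \mathsf e=\pi_\#\mu-Q\,dx,\quad \sigma=\mathsf e-\tfrac12D.$$
For horizontal $X$, the first variations along $\psi(y)X(x)$ and $\phi(x)\nabla\psi(y)$ give
$$\int\big[\psi(\operatorname{div}X-P^\perp\!:\!\nabla X)+\nabla\psi\cdot PX+\psi X\cdot h\big]d\mu=0,\tag{2.1}$$
$$\int\big[\phi\,P\!:\!\nabla^2\psi+\nabla\psi\cdot P\nabla\phi+\phi\nabla\psi\cdot h\big]d\mu=0.\tag{2.2}$$
Here $|X\cdot h|\le\gamma|X||h|$ and $|\nabla\psi\cdot PX|\le|\nabla\psi||P^\perp X|\le\gamma|\nabla\psi||X|$.

The *mass ratio* of a ball $B\subset\mathbb R^m$ is $\vartheta(B)=\mu(\pi^{-1}B)/|B|$. For a measure $\nu$ put $\nu^*(x,r)=\sup_{R>r}R^{-m}\nu(B_R(x))$ and $\nu^*(x)=\nu^*(x,0)$.

We begin with a form of the Almgren–Brakke Lipschitz approximation (compare [B, M1]).

**Lemma 2.1.** *There are $\lambda_0,\varsigma>0$ with the following property. Suppose $\vartheta(B_2)\le Q+1$, $|\vartheta(B_1)-Q|\le\frac12$ and $\int_{C_2}(\gamma^2+|h|^2)\,d\mu\le\Lambda\le\lambda_0$. Then:*

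(a) *$|\vartheta(B)-Q|\le\frac18$ for all balls $B\subset B_{7/4}$ of radius at least $\frac18$.*

(b) *$|\sigma|(B_1)\le C\Lambda$. For $\lambda\le\lambda_0$, we have $|\sigma|\le C\lambda D$ on the set $K_\lambda$ of $x\in B_1$ with $\int_{C_r(x)}(\gamma^2+|h|^2)\le\lambda r^m$ for all $r\le1$.*

(c) *There is a set $Y\subset\mathbb R^n$ of at most $Q$ points such that, for each $\xi\ge1$, the fibre of the varifold over $x\in B_1\setminus F$ is within Hausdorff distance $\xi\sqrt\Lambda$ of $Y$, where $|F|+\mu(\pi^{-1}F)\le C(\xi^{-2-\varsigma}+\Lambda)$.*

(d) *$\mu(C_{1/2}\cap\{\operatorname{dist}(y,Y)>1\})\le C\int_{C_2}|h|^2$.*

*Proof.* Call $z\in C_{15/8}$ *thick* if $\mu(B_r(z))\ge cr^m$ for all $r\le\frac18$. By monotonicity, almost every other point is the centre of a ball $B$ with $\int_B|h|^2\ge\mu(B)$. By Besicovitch's theorem these points have mass at most $C\int|h|^2$.

The thick points lie in boundedly many unit balls. Translate these vertically and apply Allard's compactness theorem. As $\Lambda\to0$, $\mu$ becomes weakly close to a sum of $Q$ horizontal discs, with vanishing mass away from them. This proves (a).

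Fix a small $\lambda_1$, take $\lambda_0\ll\lambda_1$, and let $K=K_{\lambda_1}$. For $x\in K$, (a) lets us iterate the last statement on $C_r(x)$ for dyadic $r$. We obtain $Q$-tuples of heights that change by at most $r$ when $r$ is halved or $x$ is moved by at most $r$ in $K$. They converge to a Lipschitz $Q$-valued function $f$ on $K$. Comparison with approximate tangent planes shows that the varifold over $K$ is the graph of $f$.

For $x\notin K$ the iteration works down to the largest radius $r$ at which the defining inequality fails, so $\mu(C_{5r}(x))\le Cr^m$. Vitali's theorem gives $|B_1\setminus K|+\mu(\pi^{-1}(B_1\setminus K))\le C\Lambda$.

The Jacobian of $\pi$ is $1-\gamma^2/2+O(\gamma^4)$, and $\gamma^2\le C\lambda$ over $K_\lambda$. The area formula gives (b). A Lipschitz extension of $f$ has Dirichlet energy at most $C\Lambda$, so the Sobolev–Poincaré inequality for $Q$-valued maps [DS] gives (c). By (c), thick points of $C_{1/2}$ have $\operatorname{dist}(y,Y)\le1$, which gives (d). ∎

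Let $Y(x,r)$ be the set obtained by applying the lemma on $C_{2r}(x)$. By (c), nested balls of radii comparable to $r$, both with rescaled energy at most $\Lambda\ll1$, satisfy
$$d_{\mathcal H}\big(Y(x,r),Y(x',r')\big)\le Cr\sqrt\Lambda.\tag{2.3}$$

A *flat sequence* on an open set $O\subset\mathbb R^m$ consists of varifolds and numbers $\Lambda\to0$ such that, locally over $O$, $D+|\sigma|=O(\Lambda)$ and $\int|h|^2=o(\Lambda)$. Write $T_\infty,D_\infty,\mathsf e_\infty,\sigma_\infty$ for the limits of the measures divided by $\Lambda$. Lemma 2.1(b), applied on small balls, and (2.1) give
$$\lim|\sigma|/\Lambda\le CD_\infty,\qquad\operatorname{div}(\mathsf e_\infty I-T_\infty)=0.\tag{2.4}$$

**Proposition 2.2.** (i) *Every flat sequence has $\sigma_\infty\le0$.*

(ii) *If $O=\mathbb R^m$ and $\sigma_\infty=0$, then, with $k=|\log\Lambda|$ and $Y=Y(0,1)$, for every $L$*
$$\int_{C_L\cap\{\operatorname{dist}(y,Y)>k^2\sqrt\Lambda\}}\gamma^2\,d\mu=o(\Lambda).$$

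*Proof. Step 1: the best constant.* Let $c_*\ge0$ be least such that $\sigma_\infty\le c_*D_\infty$ for all flat sequences. It is finite by (2.4). Call a sequence *extremal* if $\sigma_\infty=c_*D_\infty$. If $c_*>0$, there is an extremal sequence on $\mathbb R^m$ with $D_\infty(B_1)>0$: take tangent measures at Lebesgue points where $d\sigma_\infty/dD_\infty$ is nearly $c_*$, and diagonalise.

For an extremal sequence, $D_\infty=\beta\mathsf e_\infty$ with $\beta=2/(1+2c_*)$. Radial test fields in (2.4) show that
$$r^{\beta-m}D_\infty(B_r(x))\ \text{ is nondecreasing,}\tag{2.5}$$
and that it is constant only if $T_\infty$ annihilates the radial direction.

*Step 2: extremality persists at most points.* Fix an extremal sequence on $\mathbb R^m$. Put
$$\nu=\big(D+|\sigma|+\pi_\#(|h|^2\mu)\big)\llcorner B_{10},\qquad\lambda=k^{-1/4},\qquad\Omega=\{\nu^*>\lambda\}.$$
Take a Whitney partition of unity $\phi_B$ of $\Omega$, with centres $x_B$ and radii $r_B$. Then $\nu(2B)\le C\lambda r_B^m$ and $r_B=o(1)$. Any sequence of these balls in $B_9$, rescaled and normalised by $\nu(2B)$, is therefore flat. So for some $\epsilon=o(1)$ the measure
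$$\varpi=c_*D\llcorner\Omega^c+\sum_B\big[(c_*D-\sigma)(\phi_B)+\epsilon\nu(2B)\big]\delta_{x_B}$$
is nonnegative on $B_8$.

Let $B_r(x)\subset B_4$ with $\nu^*(x,r)\le\lambda^2$, and let $\phi$ be $r^{-1}$-Lipschitz and supported in $B_r(x)$. The maximal inequality gives $|\Omega\cap B_{2r}(x)|\le C\lambda r^m$. Hence Whitney balls meeting $B_r(x)$ have radius $o(r)$. Off $\Omega$ we have $|\sigma|\le C\lambda D$. Thus
$$|(\sigma-c_*D+\varpi)(\phi)|\le o(1)\,\nu(B_{2r}(x)).$$
At unit scale this gives $\varpi(B_3)=o(\Lambda)$. By Besicovitch's theorem, all $x\in B_1$ outside a set of $\nu$-measure $o(\Lambda)$ satisfy
$$\varpi(B_r(x))+\int_{C_r(x)}|h|^2\le o(1)\,\nu(B_r(x))\quad\text{for all }r\le1.$$
Call these points *good*. Rescalings at good points, at radii with $\nu^*(x,r)\le\lambda^2$, are again extremal, and their limits satisfy $\nu_\infty\le CD_\infty$.

We also record a consequence of (2.3) and Lemma 2.1(d).

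(∗) Suppose all $x$ in a set $A_0\subset B_1$ satisfy $\nu^*(x,r_1)=o(1)$ and $r_1+\sum r\,\nu^*(x,r)^{1/2}\le W$, the sum being over dyadic $r\in[r_1,1]$. Then the mass over $A_0$ with $\operatorname{dist}(y,Y)>CW$ is $o(\Lambda)$.

*Step 3: $c_*=0$.* Otherwise choose $\beta<\beta'<2$. By Step 2, (2.5) and compactness, there is $\theta\in(0,1)$ such that $\nu^*(x,\theta r)\le\theta^{-\beta'}\nu^*(x,r)$ whenever $x$ is good, $r\le1$ and $\nu^*(x,r)\le\lambda^2$. Hence $\nu^*(x,r)\le Cr^{-\beta'}\Lambda$ for $\sqrt\Lambda\le r\le1$. By (∗), all but $o(\Lambda)$ of the energy $\int_{C_1}\gamma^2$ lies at heights within $C\sqrt\Lambda$ of $Y$.

On the other hand $D(B_3\setminus\Omega)\le\varpi(B_3)/c_*=o(\Lambda)$, and the mass over $\Omega\cap B_3$ is $o(1)$. So $\int_{C_3}\gamma=o(\sqrt\Lambda)$. Use (2.2) with a convex $\psi$ such that $|\nabla\psi|\le C\sqrt\Lambda$ and $\nabla^2\psi=I$ within $C\sqrt\Lambda$ of a given point of $Y$. It shows that the energy at those heights is at most $C\sqrt\Lambda\int(\gamma+|h|)=o(\Lambda)$. Thus $D_\infty(B_1)=0$, a contradiction. This proves (i), and $\beta=2$.

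*Step 4: reduction of (ii).* By scaling take $L=1$. Put $r_1=k\sqrt\Lambda$ and $\Xi(x,r)=r^{2-m}\nu(\bar B_r(x))/\Lambda$. Let $A$ be the set of $x\in B_1$ with $\Xi(x,r)>k$ for some $r\in[r_1,1]$. Off $A$, (∗) applies with $W=Ck^{3/2}\sqrt\Lambda$. So it suffices to prove $D(A)=o(\Lambda)$. If $m\le2$, $A$ is empty.

Suppose $m\ge3$ and $D(A)\ge\alpha\Lambda$. Besicovitch's theorem gives $\alpha'>0$ and a set $A'\subset A$ of good points such that $D(A')\ge\alpha\Lambda/2$ and
$$D(A\cap B_r(x))\ge\alpha'\nu(B_r(x))\qquad(x\in A',\ r\le1).\tag{2.6}$$
For $x\in A'$ let $\rho(x)\in[r_1,1]$ be the largest radius with $\Xi\ge\sqrt k$. Then $\rho=o(1)$ and $\nu^*(x,\rho(x))\le k^{-3/2}$.

Let $\mathcal I_r$ consist of the dyadic cubes of side $r$ containing some $x\in A'$ with $\rho(x)\le r$. Let $I^*$ be the ball concentric with $I$ of radius $20\sqrt m\,r$, and put $\Phi(r)=r^{2-m}\sum_{\mathcal I_r}\nu(I^*)^2$. Summing over small dyadic $r$,
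$$\sum_r\Phi(r)\ge c\sqrt k\,\Lambda\,\nu(A')\gg\Lambda^2.$$
So for no fixed dyadic $\theta$ can $\Phi(\theta r)\le\Phi(r)/2$ hold for all small $r$. Hence some $I\in\mathcal I_r$ satisfies
$$\sum_{I'\in\mathcal I_{\theta r},\,I'\subset I}\theta^{2-m}\nu(I'^*)^2\ge\tfrac12\nu(I^*)^2.$$

Rescale $I$ to unit size, normalise by $\nu(I^*)$, and let $\theta\to0$ slowly. The limit is extremal near $\bar I$. By (2.5), $\theta^{2-m}\nu(I'^*)\le C$, so the cubes with $\theta^{2-m}\nu(I'^*)\ge c$ carry a definite mass. Their limit set has positive $D_\infty$-measure. By (2.5), $D_\infty$ has positive finite $(m-2)$-density on this set.

Take a tangent measure $\hat D$ at a point of this set that is a Lebesgue point of $dT_\infty/dD_\infty$, with value $\hat T$. The equality case of (2.5) shows that $\hat D$ is supported in $\ker\hat T$. Also $\hat D(B_r(x))\le Cr^{m-2}$ for all balls. So $\ker\hat T$ contains a subspace $V$ of dimension $m-2$.

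Diagonalising, we find $x\in A'$ and $r\ge\rho(x)$ with $r=o(1)$ and the following property. The rescaling at $(x,r)$, normalised by $\Lambda'=r^{-m}\nu(B_r(x))$, is an extremal sequence on $\mathbb R^m$ with $T_\infty|_V=0$.

*Step 5: constancy along $V$* (compare [A2, L]). Work in the rescaled coordinates, and put $r'=r_1/r$. The definition of $\rho$ gives $\Lambda'/r'^2\le k^{-3/2}$. It also shows that each point of $A\cap B_1$ is the centre of a closed ball of radius $s\in[r',1]$ and $\nu$-measure at least $\sqrt k\,\Lambda's^{m-2}$. So $r'\to0$. By Vitali's theorem in $V$, the $r'$-neighbourhood of the projection of $A\cap B_1$ to $V$ has measure at most $C/\sqrt k$.

Multiply $\mathsf e$, $D$ and the $V\times V$ block of $T$ by a cutoff equal to $1$ on $B_2$. Project to $V$, mollify at scale $r'$, and divide by $\Lambda'$. Call the results $\bar{\mathsf e},\bar D,\bar T$. By (2.1),
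$$\nabla\bar{\mathsf e}=\operatorname{div}\bar T+F,\qquad\|\bar T\|_1\to0,\qquad\|F\|_1\le C.$$
The term $\Delta^{-1}\operatorname{div}\operatorname{div}\bar T$ tends to zero in distributions and, by the weak $(1,1)$ bound, in measure. The term $\Delta^{-1}\operatorname{div}F$ is precompact in $L^1_{\rm loc}$. So $\bar{\mathsf e}$ converges in measure to its weak limit $\frac12\bar D_\infty\in L^1$.

Outside a subset of $V$ of measure $C/K$, the slab of width $4r'$ over a point has local $\nu$-measure at most $K\Lambda'r'^{m-2}$. Each $r'$-ball in such a slab has rescaled energy at most $K\Lambda'/r'^2\to0$. Applying (i) on these balls, with a partition of unity, gives $\bar{\mathsf e}\le\frac12\bar D+o(1)K$ there.

Thus $(\bar D_\infty-\bar D)^+\to0$ in measure. Since $\bar D\ge0$ and $\int\bar D\to\int\bar D_\infty$, it follows that $\bar D\to\bar D_\infty$ in $L^1$. Uniform integrability gives $D(A\cap B_1)=o(\Lambda')$, contradicting (2.6). ∎

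## 3. The signed excess inequality

**Theorem 3.1.** *Assume the hypotheses of Lemma 2.1 with $\Lambda=\delta^2$. For every $N$ and every Lipschitz $\phi\ge0$ supported in $B_{1/4}$,*
$$\mathsf e(\phi)\le\tfrac12D(\phi)+C_N\operatorname{Lip}(\phi)\,\delta^2|\log\delta|^{-N}.$$

We need a packing lemma.

**Lemma 3.2.** *Let $\nu,\mathfrak a$ be finite measures on $\mathbb R^m$ with $\mathfrak a\le f\,dx+C\nu$ and $f^2dx\le C\nu$. Put*
$$a_j(x)=\sup\{r^{-m}\mathfrak a(B_r(x)):\nu^*(x,r)\le2^{-j}\},\qquad\mathfrak g=\sum_{j=1}^J2^ja_j^2.$$
*Then $\nu\{\mathfrak g>s\}\le Ce^{-cs}\nu(\mathbb R^m)$, uniformly in $J$.*

*Proof.* The term $C\nu$ contributes a bounded amount. Every ball lies in a comparable cube of one of finitely many dyadic grids. So we may fix a grid and replace $a_j(x)$ by $f_j(x)$, the largest average of $f$ over cubes containing $x$ which, together with all their ancestors, have $\nu$-density at most $C_12^{-j}$.

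Let $\mathcal F_j$ be the maximal cubes of density above $C_12^{-j}$, and $\Omega_j$ their union. The terms with $x\notin\Omega_j$ are dominated by a bounded geometric series. On $I\in\mathcal F_j$, the function $2^jf_j^2$ is constant and bounded, and $\nu(I)\le C2^{-j}|I|$. For a large fixed $l$, the sets $I\setminus\Omega_{j-l}$ fill half of $I$ and have bounded overlap. So for $I_0\in\mathcal F_{j_0}$ the $L^2$ maximal theorem gives
$$\sum_{j\le j_0}\sum_{I\in\mathcal F_j,\,I\subset I_0}2^jf_j^2\,\nu(I)\le C2^{-j_0}|I_0|+C\int_{I_0}f^2\le C\nu(I_0).$$
This is a Carleson condition with bounded coefficients. The John–Nirenberg stopping argument gives the claim. ∎

*Proof of Theorem 3.1. Step 1: reduction to one point.* We may assume $\delta$ is small. Put $k=|\log\delta|$, $\eta=k^{-N}$, and
$$\mathfrak h=\eta\,\pi_\#(|h|^2\mu),\quad\tilde\sigma=\sigma-\mathfrak h,\quad\nu=D+|\sigma|+\mathfrak h,\quad\mathfrak a=\pi_\#(\gamma\mu),$$
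with all measures restricted to $B_1$. Then $\nu(B_1)\le C\delta^2$. Since $\pi_\#\mu\le Q\,dx+\nu$, Cauchy–Schwarz shows that Lemma 3.2 applies. Take $J=\lfloor k\rfloor$ there.

Write $\tilde\sigma(x,t)=G_t*\tilde\sigma(x)$, and similarly for other measures. Let $t_j=3^{-j/8}\delta^{1/m}$, let $\mathsf B$ be Brownian motion with generator $\Delta$, and set
$$S(x)=\mathbb P\big(\tilde\sigma(x+\mathsf B_{t_j},t_j)>0\text{ for all }j\ge0\big).$$
Iterating the inequality $\tilde\sigma(\cdot,t_j)^+\le1_{\{\tilde\sigma(\cdot,t_j)>0\}}\,G_{t_j-t_{j+1}}*\tilde\sigma(\cdot,t_{j+1})^+$ gives
$$\tilde\sigma(\phi)\le C\operatorname{Lip}(\phi)\Big(\int_{B_{1/2}}S\,d\tilde\sigma^++\sqrt{t_0}\,\delta^2\Big).$$
Each of the sets $\{\nu^*\le\eta^2\}$, $\{S\le\eta\}$ and $\{\mathfrak g>C_N\log k\}$ contributes at most $C\eta\delta^2$. For the first use Lemma 2.1(b), and for the third Lemma 3.2. It remains to exclude a sequence with $\delta\to0$ and points of $B_{1/2}$, translated to $0$, such that
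$$\nu^*(0)>\eta^2,\qquad S(0)>\eta,\qquad\mathfrak g(0)\le C\log k.\tag{3.1}$$

*Step 2: almost all scales are regular.* Let $q_j=-\log\mathbb P(\tilde\sigma(\mathsf B_{t_j},t_j)>0)$. Along each residue class of $j$ modulo $8$, the variables $\mathsf B_{t_j}/\sqrt{t_j}$ form a stationary Gaussian Markov chain with correlation $3^{-1/2}$. By Nelson's theorem [N], its transition operator has norm $1$ from $L^2$ to $L^4$. Following it by multiplication by an indicator $1_A$ gives norm at most $\mathbb P(A)^{1/4}$ on $L^2$. Hence
$$\sum_jq_j\le-32\log S(0)\le C\log k.$$
Put $q(t)=q_j$ for $t\in[t_{j-1},t_{j-2})$.

For a small constant $c_0$ define
$$\Lambda(t)=\sup_{t'\ge t}\max\{\mathsf e(0,t'),c_0\nu(0,t')\},\qquad E=t\Lambda,\qquad\kappa=-\log\Lambda.$$
A prime will denote $t\,d/dt$, and $ds=dt/t$. The function $\Lambda(t)$ is comparable to $\nu^*(0,\sqrt t)$, and $0\le\kappa'\le C$.

Define $\kappa_0<\dots<\kappa_{Q^2}=\sqrt k$ by $\kappa_{l+1}=\kappa_l^{20}$. By (3.1) there are $\tau_l$ with $\kappa(\tau_l)=\kappa_l$. From now on $\tau_0\le t\le\tau_{Q^2}$, so that $t\le\delta^{2/m}$. Cutting off Gaussians at $|x|=t^{1/4}$ causes errors $O(e^{-c/\sqrt t})$, which we ignore.

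The rescalings by $\sqrt t$, normalised by $\Lambda(t)$, are flat sequences on $\mathbb R^m$. If $q(t)$ stays bounded, then $\sigma_\infty=\mathfrak h_\infty=0$. Otherwise the heat extension of $\tilde\sigma_\infty$ would be strictly negative, by Proposition 2.2(i). Moreover
$$\tilde\sigma(0,t)\ge-q_j\sup_x|\tilde\sigma(x,t_j)|\frac{G_{t-t_j}(x)}{G_{t_j}(x)}\ge-o(1)\,q(t)\Lambda(t).\tag{3.2}$$
The last inequality holds because $|\tilde\sigma(x,t_j)|/\Lambda$ tends to zero locally uniformly in $x/\sqrt t$ and grows at most polynomially, while $t-t_j\le t_j/2$.

Choose $\bar q\to\infty$ so slowly that these conclusions hold uniformly when $q(t)\le\bar q$. Call such $t$ *regular*. The other scales have $ds$-measure $o(\log k)$.

By (2.4), if $c_0$ is small, then $c_0\nu(0,t)<\Lambda(t)$ at regular scales. So almost every regular $t$ is of one of two kinds:

- *passive*, where $\kappa'=0$ and $E'=E$;
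- *active*, where $E$ and $E'$ agree with $t\,\mathsf e(0,t)$ and its derivative.

*Step 3: monotonicity.* Use (2.1) with $\psi=1$ and $X=xG_t$, noting that $G_t'=-\frac12\operatorname{div}X$. At active scales,
$$E'=t\sigma(0,t)+R+O\big(\sqrt{t/\eta}\,E\big)\ge R-bE,\qquad R=\tfrac14\int|P^\perp x|^2G_t\,d\mu.\tag{3.3}$$
Here $b=o(1)q+t^{1/4}$, so $\int b\,ds=o(\log k)$. It follows that $E(t)\le k^{o(1)}E(t')$ for $t\le t'$.

Put $Y(t)=Y(0,\sqrt t)$, and sum (2.3) from $\tau_0$ to $t$. Use this almost monotonicity on the last $\kappa$ units of $s$, and the bound $E(t')\le t'$ before them. We get
$$d_{\mathcal H}(Y(t),Y(\tau_0))\le\kappa^2\sqrt E.\tag{3.4}$$

*Step 4: a window with fixed clusters.* The numbers $w_l=\kappa_l^4\sqrt{E(\tau_l)}$ increase. Choose $l$ so that no distance between points of $Y(\tau_0)$ lies in $(w_l,w_{l+1}]$. Let $Y'\subset Y(\tau_0)$ be a maximal subset with mutual distances above $w_{l+1}$.

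For $t\in[\tau_l,\tau_{l+1}]$ put $w=\min\{w_{l+1},\sqrt t/k\}$. Then $w\gg w_l+\kappa^2\sqrt E$. By (3.4), $Y(t)$ lies within $o(w)$ of $Y'$.

Let $\varrho=\min\{\operatorname{dist}(y,Y(t)),w\}$. Applying Lemma 2.1(c) and (2.3) on dyadic annuli, and using $w^2\Lambda=o(E)$, gives
$$\int_{\{\varrho>K\sqrt E\}}\varrho^2G_t\,d\mu\le(CK^{-\varsigma}+o(1))E\qquad(K\ge1).\tag{3.5}$$
Take a smooth $\zeta$ with $0\le d\zeta/dr\le1$, equal to $r$ on $[0,\frac18]$ and constant on $[\frac14,\infty)$. Put
$$\psi=w^2\zeta\big(\operatorname{dist}(y,Y')/w\big)^2,\qquad H=\int\psi G_t\,d\mu,\qquad I=\tfrac12\int\nabla\psi\cdot Px\,G_t\,d\mu.$$

*Step 5: a frequency inequality.* By (2.1) with $X=xG_t$,
$$H'=I+o(E),\qquad I^2\le4HR\le CHE.$$
The term containing $\psi'$ is $o(E)$ by (3.5), and the other errors are $O(w^2\Lambda)$. At active scales, (2.2) with $\phi=G_t$ and Proposition 2.2(ii) give
$$I=2tD(0,t)+o(E)=(4+o(1))E.$$
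The term containing $h$ is $O(tw\sqrt{\Lambda/\eta})=o(E)$. With (3.3), at active scales,
$$(H/E)'\le\frac IE-\frac{I^2}{4E^2}+o(1)+b\frac HE=o(1)+b\frac HE.$$

Let $v=\max\{H/E,v_0\}$, with $v_0$ a large constant. We always have $(\log v)'\le C$. We have $v'\le0$ wherever $E'\ge E/2$, that is, wherever $\kappa'\le\frac12$. Also $v(\tau_l)\le C\kappa_l^8$. So throughout the window
$$\log v\le8\log\kappa_l+o(\log k)+o(1)\int_{\rm active}\frac{d\kappa}v.\tag{3.6}$$

*Step 6: contradiction.* By Lemma 2.1(c), $\psi\le CvE$ on $Y(t)$. Hence $\sqrt\psi\le C\sqrt{vE}+\varrho$. At an active scale, (3.5) with a large fixed $K$ gives
$$3E\le I\le\int\sqrt\psi\,\gamma|x|G_t\,d\mu\le E+C\sqrt{vEt}\,\sup_{r\ge\sqrt t}r^{-m}\mathfrak a(B_r).$$
So the square of the supremum is at least $c\Lambda/v$. Therefore
$$\int_{\rm active}\frac{d\kappa}v\le C\mathfrak g(0)\le C\log k.$$
Since $\kappa_l$ is a fixed positive power of $k$, (3.6) gives $v\le\kappa_l^9$. But then the same integral is at least $(\kappa_l^{20}-\kappa_l-o(\log k))/\kappa_l^9\gg\log k$. ∎

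## 4. Linearising a Brakke flow

Let $\mathcal Q_r=B_r\times(-r^2,r^2)$ and $\mathcal Q_r^-=B_r\times(-r^2,0]$, in $\mathbb R^m\times\mathbb R$. We consider flows in slabs over such cylinders, with support away from the top and bottom of the slab.

A *solution* is a smooth function $g(x,t)$ whose graphs move by mean curvature. We use the following classical facts [F], which hold up to the final time.

- **(S1)** Solutions with bounded $\nabla g$ and $\nabla^2g$ satisfy interior estimates of all orders. Interior $C^j$ norms of the difference of two of them are bounded by $C_j$ times its supremum.
- **(S2)** If $\nabla g$ is small in $C^4$ and $g$ solves the equation up to a small error $\delta$ in $C^1$, there is a solution within $C\delta$ of $g$, with two spatial derivatives, on the cylinder of half the size. (Cut off the source and use the contraction principle for heat potentials.)
- **(S3)** For fixed $j\ge2$, the Cauchy problem on $\mathbb R^m\times[0,1]$ is solvable for data small in $C^{j,1/2}$, with Lipschitz dependence on the data.

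### Notation and height estimates

A *reference* is a smooth family of graphs $\Sigma_t$ of $g$, with $|\nabla g|\le\kappa_0$ and all other derivatives of orders $1$ to $20$ bounded by $\kappa\le\kappa_0$. Here $\kappa_0$ is a small constant.

Let $\mathbf A,\mathbf H,\mathbf v$ be its second fundamental form, mean curvature and normal velocity. Put $R=\mathbf v-\mathbf H$, and $\mathcal J\xi=\Delta^\perp\xi+\mathbf A\!:\!\mathbf A_\xi$ for normal $\xi$. A dot denotes the normal time derivative.

Let $\mathbf p$ be the nearest point projection. All objects on $\Sigma_t$, including its tangent projection $\Pi$, are pulled back by $\mathbf p$. For $X$ tangent to $\Sigma_t$ define
$$u=z-\mathbf p,\quad d=|u|,\quad u_X=-P^\perp X,\quad w=h-\mathbf H,\quad\gamma^2=\sum_i|u_{e_i}|^2,\quad T(X,Y)=u_X\cdot u_Y.$$
The vectors $u_X$ and $w$ play the roles of $\nabla_Xu$ and $\partial_tu$. The excess is
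$$\mathsf e_t=\mathbf p_\#\big((1+u\cdot\mathbf H)\mu_t\big)-Q\,\mathcal H^m\llcorner\Sigma_t.$$
Differentiating $u\perp T\Sigma_t$ gives the first two of the standard formulas
$$\nabla\mathbf p=(I-\mathbf A_u)^{-1}\Pi,\qquad\partial_t\mathbf p=\mathbf v+(I-\mathbf A_u)^{-1}\sum_i(u\cdot\nabla_i\mathbf v)e_i,\qquad\dot{\mathbf H}^\perp=\mathcal J\mathbf v.\tag{4.1}$$
Since $\nabla^2(d^2/2)=I-\nabla\mathbf p$ and $\partial_t(d^2/2)=-u\cdot\mathbf v$,
$$(\partial_t-P\!:\!\nabla^2)d^2\le-\gamma^2+C\kappa^2d^2+2d|R|,\qquad|P\nabla d^2|\le2d\gamma.$$
Insert a cutoff, and use (1.1) and the weighted monotonicity formula. On the support we obtain
$$\sup_{\mathcal Q^-_{3/4}}d^2+\iint_{\mathcal Q^-_{3/4}}\gamma^2\le C\iint_{\mathcal Q_1^-}d^2+C\sup|R|^2.\tag{4.2}$$
If $R=0$ and $0<t-t_1\le\rho^2\le1$, we obtain in the same way
$$d^2(z,t)\le C\int_{C_\rho(x)}d^2\,G_{t-t_1}(\cdot-x)\,d\mu_{t_1}+Ce^{-c\rho^2/(t-t_1)}\sup d^2.\tag{4.3}$$

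### Propagation of multiplicity

Brakke flows can lose mass, so the number of sheets must be tracked. Let $\vartheta_t$ be the mass ratio of $\mu_t$.

**Lemma 4.1.** *For $\eta\in(0,\frac18]$ there is $\epsilon>0$ with the following property. Suppose the support over $\mathcal Q_{10r}$ lies within $\epsilon r$ of a horizontal plane. If $-4r^2\le t_1\le t_2-r^2\le3r^2$, there is an integer $q\ge0$ such that $\vartheta_{t_1}(B)\ge q-\eta$ and $\vartheta_{t_2}(B)\le q+\eta$ for all balls $B\subset B_{4r}$ of radius at least $r/2$.*

*Proof.* Let $r=1$ and $\epsilon\to0$. By (4.2), $\iint\gamma^2\to0$. By (1.1), $\iint|h|^2\le C$, and $\mu_t(\zeta(x)^2)$ is nonincreasing up to $o(1)$. Choose a time in $(t_1,t_2)$ with $\int|h|^2\le C$. The varifolds at these times converge to an integral varifold in a plane with $L^2$ mean curvature. Its multiplicity is a constant $q$. ∎

Thus the inequality $\vartheta<Q-\eta$ propagates forward in time, and $\vartheta>Q+\eta$ propagates backward. Halving or doubling the radius $r$, or moving the centre by $r$, costs time $r^2$. So we can descend from radius $r$ to radius $\varrho$, travel a distance $L$, and ascend again, at total time cost $C(r^2+L\varrho)$. This requires flatness at the scales used. We call this *chaining*.

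Here is a first application. Suppose the support over $\mathcal Q_1^-$ lies within $\delta$ of a reference and has a point over $B_{1/2}\times\{0\}$. Monotonicity gives a definite mass ratio near that point at slightly earlier times. Chain backward, with $Q=0$ and small $\eta$, at scale $C\delta$. The projected support is then $C\delta$-dense in $\mathcal Q^-_{3/4}$. Hence:

- **(S4)** Any other graph that is Lipschitz in $(x,t)$, and has the support in its $\delta$-neighbourhood, lies within $C\delta$ of the reference on $\mathcal Q^-_{3/4}$.

### The linearised relations

Write $\langle F\rangle=\iint F\,d\mu_tdt$ and $\mathsf e[\phi]=\int\mathsf e_t(\phi)\,dt$. By (1.1), the functional
$$\mathfrak m(\Phi)=\langle\partial_t\Phi+\nabla\Phi\cdot h-\Phi|h|^2\rangle$$
on compactly supported space-time test functions is a nonnegative measure.

**Proposition 4.2.** *Let $\Sigma$ be a reference on $\mathcal Q_1$. Suppose $d\le\delta$ on the support and $\|R\|_{C^2}\le\delta$, with $\delta$ small. Suppose also that $|\vartheta_t(B)-Q|\le\frac18$ for all $t$ and all balls of radius $\frac1{100}$. Then, over $\mathcal Q_{1/2}$,*
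$$\langle\gamma^2+|w|^2\rangle+\int|\mathsf e_t|\,dt+\mathfrak m\le C\delta^2.\tag{4.4}$$
*Let $\phi$ and the tangent field $X$ be supported over $\mathcal Q_{1/2}$, with $C^2$ norms at most $1$. The following hold up to errors $C_N\big(\kappa+|\log\delta|^{-N}+\|R\|_{C^2}/\delta\big)\delta^2$, with $\phi\ge0$ in the last two:*
$$\begin{aligned}
&\text{(R1)}\quad\langle\tfrac12d^2\dot\phi+\phi\,u\cdot w\rangle=0,&&\text{(R2)}\quad\langle\tfrac12d^2\operatorname{div}X+u\cdot u_X\rangle=0,\\
&\text{(R3)}\quad\langle\phi\gamma^2+u\cdot u_{\nabla\phi}+\phi\,u\cdot w\rangle=0,&&\text{(R4)}\quad\mathsf e[\operatorname{div}X]=\langle T\!:\!\nabla X+w\cdot u_X\rangle,\\
&\text{(R5)}\quad\langle\phi|w|^2+w\cdot u_{\nabla\phi}\rangle\le\mathsf e[\dot\phi],&&\text{(R6)}\quad\mathsf e[\phi]\le\tfrac12\langle\phi\gamma^2\rangle.
\end{aligned}$$

*Proof. Step 1: identities.* Put $\mathcal E=\int(d+\gamma)(d+\gamma+|w|)\,d\mu_t$. We use (4.1), $PX=X+u_X$ and $X\cdot h=-u_X\cdot h$. For a normal field $\xi$, the first variations along $(u\cdot\xi)X$ and along $\xi$ give
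$$\int\big[\xi\cdot u_X+u\cdot(\nabla_X\xi+\xi\operatorname{div}X)\big]d\mu_t=O(\mathcal E),\qquad\int[w\cdot\xi-u\cdot\mathcal J\xi]\,d\mu_t=O(\mathcal E).\tag{4.5}$$
For the second identity, expand $\operatorname{div}_P\xi=-\xi\cdot\mathbf H-\mathbf A_\xi\!:\!\mathbf A_u+\sum u_{e_i}\cdot\nabla_i^\perp\xi+O(d^2+\gamma^2)$ and apply the first.

Relations (R2) and (R3) are the first variations along $\frac12d^2X$ and $\phi u$. Relation (R1) is the formula for $\mathfrak m(\frac12\phi d^2)$.

The first variation along $X$ says that, up to $O(\kappa\mathcal E)$, the integral of
$$\operatorname{div}X-T\!:\!\nabla X-w\cdot u_X+\Big[\mathbf A_u\!:\!\nabla X+\sum_iu_{e_i}\cdot\mathbf A(e_i,X)-\mathbf H\cdot u_X\Big]$$
vanishes. By (4.5) and the Codazzi equation, the bracket may be replaced by $(u\cdot\mathbf H)\operatorname{div}X$. This is (R4).

For (R5) take $\Phi=\phi(1+u\cdot\mathbf H)$. Up to terms with integral $O(\kappa\mathcal E+\delta\int\phi|w|^2+\delta\|R\|_{C^2})$,
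$$\partial_t\Phi=\dot\phi(1+u\cdot\mathbf H)-\phi\,\mathbf v\cdot\mathbf H+u\cdot(\nabla_{\nabla\phi}\mathbf H+\phi\mathcal J\mathbf H),$$
$$\nabla\Phi\cdot h-\Phi|h|^2=-\phi|w|^2-w\cdot u_{\nabla\phi}-\mathbf H\cdot u_{\nabla\phi}-\phi\mathbf H\cdot w-\phi|\mathbf H|^2u\cdot\mathbf H.$$
By (4.5), we may replace $-\mathbf H\cdot u_{\nabla\phi}-\phi\mathbf H\cdot w$ by $u\cdot(\nabla_{\nabla\phi}\mathbf H+\mathbf H\Delta\phi-\mathcal J(\phi\mathbf H))$. This cancels the last term of $\partial_t\Phi$. Since $\iint_\Sigma(\dot\phi-\phi\,\mathbf v\cdot\mathbf H)=0$, we get, with the same errors,
$$\langle\phi|w|^2+w\cdot u_{\nabla\phi}\rangle+\mathfrak m(\Phi)=\mathsf e[\dot\phi-\phi\,\mathbf v\cdot\mathbf H].\tag{4.6}$$
Every error term containing $w$ carries a factor $\phi+|\nabla\phi|$. Once (4.4) is known, all errors in (R1)–(R5) have the stated size.

*Step 2: the energy bound.* By chaining, mass ratios in the interior are within $\frac18$ of $Q$ at all times and at all small radii down to $\sqrt\delta$.

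Fix a time, a point $x\in\Sigma_t$ and $r\le\sqrt\delta$. On the support, $\mathbf p^{-1}(B_r(x))$ lies between the straight cylinders over $T_x\Sigma_t$ of radii $(1\pm C\sqrt\delta)r$. The squared tilt relative to that plane is at most $2\gamma^2+Cr^2$, and $r^2|h|^2\le2\delta|w|^2+Cr^2$. So Lemma 2.1(a) can be iterated downward as long as the averages of $\mathbf p_\#((\gamma^2+\delta|w|^2)\mu_t)$ stay small.

At almost every point where the iteration never stops, the fibre of $\mathbf p$ has $Q$ points, counted with multiplicity. Cover the other points by their stopping balls. The Jacobian of $\mathbf p$ is $(1+u\cdot\mathbf H+O(\kappa^2d^2))(1-\gamma^2/2+O(\gamma^4))$. Hence, on a slightly smaller ball,
$$|\mathsf e_t|\le C\int(\gamma^2+d^2+\delta|w|^2)\,d\mu_t.\tag{4.7}$$
We have $\langle\gamma^2\rangle\le C\delta^2$ by (4.2), and $\langle|w|^2\rangle\le C$ by (1.1). Now (4.7) and (4.6), with $\phi$ the square of a cutoff, give $\langle|w|^2\rangle\le C\delta$. Repeating this once gives (4.4).

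*Step 3: the sign.* Consider first a time with $\int(\gamma^2+|w|^2)\le\delta$. Put $\nu=\mathbf p_\#((\gamma^2+|w|^2)\mu_t)$, $\lambda=\delta^{1/(8m)}$ and $\sigma=\mathsf e_t-\frac12\mathbf p_\#(\gamma^2\mu_t)$. On $\{\nu^*\le\lambda\}$, Step 2 gives $|\sigma|\le C\,\mathbf p_\#((\lambda\gamma^2+\kappa d^2)\mu_t)$.

Take a Whitney partition $\phi_B$ of $\{\nu^*>\lambda\}$. Its radii satisfy $r_B\le C\lambda^4$ and $\sum\lambda r_B^m\le C\|\nu\|$. Apply Theorem 3.1 over the tangent plane at a nearby point of $\{\nu^*\le\lambda\}$, at scale $Cr_B$. The rescaled energy there is at most $C\lambda$, and Step 2 supplies the mass hypotheses. The flat and curved values of $\sigma(\phi\phi_B)$ differ by at most $C(r_B+\delta)r_B^m$. So $\sigma(\phi\phi_B)\le C_N\lambda|\log\delta|^{-N}r_B^m$. Sum over $B$ and integrate in time.

The remaining times have measure at most $C\delta$. The first variation along $\phi u$ at a fixed time, followed by Cauchy–Schwarz, bounds their contribution to $\langle\gamma^2\rangle$ by $C\delta^{5/2}$. By (4.7) they are negligible. This proves (R6). ∎

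**Lemma 4.3.** *Suppose in addition that $R=0$. Then, for normal fields $\xi$ supported over $\mathcal Q_{1/2}$,*
$$\langle u\cdot(\dot\xi+\mathcal J\xi-|\mathbf H|^2\xi)\rangle=O(\delta^2\|\xi\|_{C^2}).\tag{4.8}$$
*On $\mathcal Q_{1/4}$ there is a graph $\Sigma'$ of a function $g'$ such that $\|g'-g\|_{C^j}\le C_j\delta$ and $\|R'\|_{C^j}\le C_j\delta^2$ for all $j$, and $(\mu_t-Q\mathcal H^m\llcorner\Sigma'_t)\,dt=O(\delta^2)$ as a distribution of fixed order.*

*Proof.* The formula for $\mathfrak m(u\cdot\xi)$, with (4.5) and (4.4), gives (4.8). So $\bar u=Q^{-1}\mathbf p_\#(u\mu_t)$ solves $\dot{\bar u}^\perp=\mathcal J\bar u$ up to a distribution of size $\delta^2$. Cut off this error and solve it away, by duality with the Schauder estimates for the adjoint Cauchy problem. Then $\bar u=v+O(\delta^2)$ in distributions, where $v$ solves the linear equation in the interior. Interior regularity gives $\|v\|_{C^j}\le C_j\delta$.

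Let $\Sigma'$ be the normal graph of $v$. It moves by mean curvature up to a quadratic error. By Taylor expansion and (4.4), both $\langle\Phi\rangle$ and $Q\iint_{\Sigma'}\Phi$ equal $Q\iint_\Sigma[\Phi+v\cdot(\nabla\Phi-\Phi\mathbf H)]+O(\delta^2)$. ∎

Two graphs $g_1',g_2'$ obtained in this way from different references satisfy, on interior subsets of their common domain,
$$\|g_1'-g_2'\|_{C^j}\le C_j\delta^{3/2}.\tag{4.9}$$
Indeed, the test function $\zeta(x,t)\cdot(y-g_1')$ shows that their difference is $O(\delta^2)$ in distributions. Interpolate with the bounds on high derivatives.

### A weighted inequality

Let $\phi=e^{-f}$ and $F=(\dot\phi+\Delta\phi)/\phi$. Assume $F\ge0$ and $\nabla^2f\le\frac12\beta(t)I$ on $\Sigma_t$. Put
$$Z=w-u_{\nabla f},\qquad\Gamma=F+\beta,\qquad\mathcal G=\dot\Gamma-\beta\Gamma-\Delta\Gamma,\qquad W=\mathsf e_t(\phi)-\tfrac14\int\Gamma d^2\phi\,d\mu_t.$$
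Ignore errors and cutoffs for the moment. Relations (R5), (R4) with $X=\nabla\phi$, and (R6) give
$$\langle\phi|Z|^2\rangle\le\mathsf e[F\phi]+\langle\phi\,T\!:\!\nabla^2f\rangle\le\tfrac12\langle\Gamma\phi\gamma^2\rangle.$$
Relations (R1)–(R3) give
$$\langle\Gamma\phi\gamma^2\rangle=-\langle\Gamma\phi\,u\cdot Z\rangle+\tfrac12\langle d^2\operatorname{div}(\phi\nabla\Gamma)\rangle,$$
$$\langle\Gamma\phi\,u\cdot Z\rangle=-\tfrac12\langle d^2(\dot\Gamma\phi+\Gamma F\phi+\nabla\Gamma\cdot\nabla\phi)\rangle.$$
Combine these, with all test functions multiplied by a cutoff $\chi(t)\ge0$:
$$\Big\langle\chi\phi\Big(\big|Z+\tfrac12\Gamma u\big|^2+\tfrac14\mathcal Gd^2\Big)\Big\rangle\le\int\chi'W\,dt.\tag{4.10}$$
This is a linear combination of (R1)–(R6). Its errors can therefore be estimated locally, with a partition of unity.

## 5. Points of infinite order

Take the time in Theorem A to be $0$, and write $\tau=-t$. For $z\in M_0$ define $\omega(z,r)$ as follows. Consider solutions $g$ on $\mathcal Q_{2r}^-$, in any orthonormal coordinates centred at $z$, with $|\nabla g|\le1$ and $r|\nabla^2g|\le1$. For each, take the largest distance from $M_t\cap B_r(z)$ to the graph at time $t$, over $-r^2<t\le0$. Then $\omega(z,r)$ is the infimum of these distances. Clearly
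$$\omega(z,r)\le r,\qquad\omega(z',r')\le\omega(z,r)\quad\text{if }|z'-z|+r'\le r.$$
We say $z$ has *infinite order* if $\omega(z,r)=O(r^J)$ for every $J$.

**Proposition 5.1.** *Conclusions 1 and 2 of Theorem A hold near every point of infinite order.*

The proof is a space-like unique continuation argument with a convexified Gaussian weight; compare [EF].

*Proof. Step 1: normalisation.* Let the point be $0$. The support of any tangent flow is dilation invariant and locally contained in a smooth flow. So the tangent flow is a plane of multiplicity $Q=\Theta(0,0)$.

By (S4) and (S1), nearly optimal solutions at consecutive dyadic scales differ by $O(r^J)$, with all derivatives. Sum these differences, rotate and dilate. For any prescribed small $\epsilon$ we may then assume the following for all $r\le2$:

- at scale $r$ the flow is $\epsilon$-close to the horizontal plane of multiplicity $Q$;
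- $|y|\le\epsilon(|x|^2+\tau)$ on the support;
- there is a solution $g^r$ on $\mathcal Q_r^-$ with $\|g^r\|_{C^{30}}\le\epsilon$, such that $|y-g^r|\le\min\{r^{1200},C_Jr^J\}$ on the support, for every $J$.

Fix a small $\rho_0$. For $\rho\in[\rho_0,2\rho_0]$ and large $\lambda$, consider the following statement.

$I(\lambda,\rho)$: *there is a solution $g_\lambda$ on $\mathbb R^m\times[-1/\lambda,0]$, small in $C^{30}$, such that $|y-g_\lambda|\le e^{-\lambda^{1/4}}$ on the support over $B_\rho$.*

For any given $\lambda_0$, $I(\lambda_0,2\rho_0)$ holds with $g_{\lambda_0}=0$ if $\epsilon$ is small. We show that $I(\lambda,\rho)$ implies $I(C_0\lambda,\rho-3\lambda^{-1/4})$, where $C_0=C_0(\rho_0)>1$.

*Step 2: the weight.* For $\theta=\lambda\tau<1/e$ put $L=\log(1/\theta)$ and
$$f=\frac{|x|^2}{4\tau}-\lambda(L-\log L-c_1),\qquad\phi=e^{-f},\qquad\ell=\Big(\frac\tau{\lambda L}\Big)^{1/2}\ge\tau.$$
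Choose $c_1$ so that the largest spatial radius of $\mathcal B=\{f\le0\}$ is $\rho-\lambda^{-1/4}$. This radius is attained at some $\theta_*\ge c(\rho_0)$. On $\mathcal B$ we have $\theta\le\theta_1$, where $\theta_1\to0$ as $\rho_0\to0$.

We work in a parabolic $C\ell$-neighbourhood of $\mathcal B$. There $|x|^2\le C\theta L$, and the derivatives of $f$ are bounded at scale $\ell$.

Cover this region by boundedly overlapping *cells* $c$, which are translates of $\mathcal Q_\ell$, so that the concentric cylinders $1000$ times smaller still cover it. A star denotes the maximum over cells within a fixed multiple of $\ell$.

On each cell the support is within $\tau^{100}e^{-\lambda^{1/4}/2}$ of either $g_\lambda$ or some $g^r$. For $\tau\ge\lambda^{-2}$ use $g_\lambda$. For $\tau\le\lambda^{-2}$ use the better of $g_\lambda$ and $g^r$, with $r=\tau^{1/6}$.

The multiplicity hypothesis of Proposition 4.2 holds on each cell. To see this, chain at scale $\tau^2$ from the cell to the axis $x=0$. There the mass ratios at scale $c\sqrt\tau$ are known from Step 1.

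*Step 3: a centre manifold.* Let $\omega_c$ be the least value of $\sup|y-g_c|$ on the support over $c$, among solutions $g_c$ on $c$ with $|\nabla g_c|\le1$ and $\ell|\nabla^2g_c|\le1$. By (S4) and (S1), a minimiser is a reference on a smaller cell after rescaling. Apply Lemma 4.3 to it. Glue the corrected graphs by a partition of unity, to obtain a function $g$.

Comparison with $g_\lambda$ or $g^r$ shows that $g$ is small in $C^{20}$. Interpolation with the bound $|y|\le\epsilon(|x|^2+\tau)$ gives $|\nabla g|^2\le C\theta L$.

Use $g$ as the reference. Let $\|R\|_c$ be the $C^2$ norm of $R$ on $c$, with derivatives scaled by $\ell$. By (4.9), and since $\omega_c\le C\ell^3$,
$$\sup_cd\le C\omega_c^*,\qquad\ell^2\|R\|_c\le C\ell\,\omega_c^*.$$
Put $\delta_c=\sup_cd+\ell^2\|R\|_c$. By (S2), $\omega_c\le C\delta_c^*$. So (4.2) gives
$$\ell^2\|R\|_c\le C\ell\,\delta_c^*,\qquad\delta_c^2\le\frac C{|c|}\iint_{4c}d^2+C\ell^2(\delta_c^*)^2.\tag{5.1}$$

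*Step 4: the Carleman estimate.* In (4.10) we may take $\beta=(1+C\theta L)/\tau$. Direct computation gives
$$F=\frac\lambda\tau\Big(1-\frac1L\Big)-\frac{|\Pi^\perp x|^2}{4\tau^2}-\frac b\tau,$$
where $b$ is bounded with its derivatives. Here $\Pi^\perp x=O(\theta L)$, and its first derivatives are $O(\sqrt{\theta L})$. Hence $F\ge0$ and, for small $\rho_0$,
$$\mathcal G=\frac\lambda{\tau^2}\big(L^{-2}+O(\theta L^2)\big)\ge\frac\lambda{2\tau^2L^2}.$$

Apply (4.10) with a space-time cutoff equal to $1$ on $4c$ for every cell $c$ meeting $\mathcal B$. For fixed $\lambda$ we have $\delta_c=O(\tau^J)$ for every $J$. So all sums below converge, and there is no boundary term at $\tau=0$.

By Proposition 4.2 with $N=9$, the error from a cell is at most
$$C\big(\ell+(\lambda^{1/4}+L)^{-9}\big)\ell^{-4}\phi\,(\delta_c^*)^2|c|\le C\big(\theta^{1/2}L^{7/2}+\lambda^{-1/4}\big)\,\mathcal G\phi\,(\delta_c^*)^2|c|.$$
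The prefactor is as small as we wish if $\rho_0$ is small and $\lambda$ is large.

Cells not contained in $\mathcal B$ have $\phi\le C$. By (4.4), they contribute at most $C\sum\ell^{-4}\delta_c^2|c|\le C$. This includes all terms with derivatives of the cutoff.

Let $\mathcal S=\sum\mathcal G\phi\,\delta_c^2|c|$, summed over the cells meeting $\mathcal B$. The weights $\mathcal G\phi$ are comparable on neighbouring cells. So (4.10) and (5.1) give $\mathcal S\le\frac12\mathcal S+C$, and $\mathcal S\le C$.

*Step 5: iteration.* At time $t_*=-\theta_*/\lambda$ we have $f\le-c\lambda^{3/4}$ on $B_{\rho-2\lambda^{-1/4}}$. So $d\le e^{-c\lambda^{3/4}}$ there.

Take a cutoff $\zeta$ equal to $1$ on this ball and supported in $B_{\rho-\lambda^{-1/4}}$. Solve the Cauchy problem from time $t_*$ with data $g_\lambda+\zeta(g-g_\lambda)$. By (S3), the new solution differs from $g_\lambda$ by at most $C\lambda^Ce^{-\lambda^{1/4}}$ in any fixed norm. By (4.3), the support over $B_{\rho-3\lambda^{-1/4}}$ stays within $e^{-c\lambda^{1/2}}$ of it up to time $0$. This gives the induction step.

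The changes of norm and the losses of radius are summable along $\lambda_i=C_0^i\lambda_0$. So $I(\lambda_i,\rho_0)$ holds for all $i$ if $\lambda_0$ is large.

Let $\chi$ be a cutoff equal to $1$ near $0$ and supported in $(-\frac12,\frac12)$. By interior estimates, the series
$$g_{\lambda_0}+\sum_i\chi(\lambda_{i+1}t)(g_{\lambda_{i+1}}-g_{\lambda_i})$$
converges with all derivatives near $t=0$. Its graphs $\Sigma_t$ move by mean curvature at $t=0$. The support over $B_{\rho_0}$ lies within $O(\tau^J)$ of $\Sigma_t$ for every $J$.

By chaining, mass ratios at time $-\tau$ and scale $c\sqrt\tau$ are within $\frac18$ of $Q$ throughout $B_{\rho_0}$. So every blow-up about points of $\Sigma_0$ there, even with varying centres, is a plane of multiplicity $Q$ for $t<0$. Hence $M_0=\Sigma_0$, $\Theta=Q$ and $\mu_{0-}=Q\mathcal H^m\llcorner\Sigma_0$ near the origin. ∎

## 6. Points of finite order

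**Proposition 6.1.** *The points of $M_0$ that do not have infinite order form a set of dimension at most $m-1$.*

Theorem A follows from Propositions 5.1 and 6.1. The regular set is open by definition, and its complement is $\mu_{0-}$-null by the area ratio bound.

Fix $s>m-1$. We use an elementary covering fact.

(†) There is $\epsilon(s)>0$ such that $\mathcal H^s(S)=0$ whenever, for some $r_0>0$, each set $S\cap B_r(z)$ with $z\in S$ and $r\le r_0$ lies within $\epsilon r$ of an $(m-1)$-plane.

Work in a compact subset of $U$. Write $\Theta(z)$ for the density at time $0$, and $\Theta_r(z)$ for the localised Gaussian ratio at scale $r$.

Let $\theta$ range over a compact interval containing no integer. By compactness and cone splitting, if $\eta$ is small, the sets $\{\theta\le\Theta\le\Theta_{r_0}\le\theta+\eta\}$ satisfy (†) at small scales. So the points of non-integer density are $\mathcal H^s$-null.

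It remains to consider $\mathcal Z=\{\Theta=Q,\ \Theta_{r_0}\le Q+\eta\}$, where $\eta$ is at our disposal. Fix a large $p$. Redefine $\omega(z,R)=R$ for $R\ge r_0$, and put
$$\tilde\omega(z,r)=\sup_{R\ge r}(r/R)^p\,\omega(z,R).$$
Then $\tilde\omega(z',r')\le2^p\tilde\omega(z,r)$ whenever $z'\in B_r(z)$ and $r'\le r$.

**Lemma 6.2.** *There are $\eta,\theta_0>0$, independent of $r_0$, with the following property. For $z\in\mathcal Z$ and $r\le\theta_0r_0$, the set $\mathcal Z\cap B_r(z)$ is covered by finitely many balls $B_{r_j}(z_j)$ centred on it, with $\theta_0r\le r_j\le r/2$ and*
$$\sum_jr_j^s\,\tilde\omega(z_j,r_j)^{2/p}\le\tfrac12r^s\,\tilde\omega(z,r)^{2/p}.$$

The lemma implies the proposition. Iterating it gives a tree of balls with $\sum r^s\tilde\omega^{2/p}<\infty$. Suppose $z\in\mathcal Z$ has $\omega(z,r)\ge r^J$ for arbitrarily small $r$. Then $z$ lies in infinitely many of these balls with $\tilde\omega\ge cr^J$. So such points are $\mathcal H^{s+2J/p}$-null. Take the union over $r_0=1/j$ and $Q$, let $p\to\infty$ and $s\downarrow m-1$, and take the union over $J$.

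*Proof of Lemma 6.2. Step 1: blow-up.* Suppose the lemma fails along a sequence with $\eta,\theta_0\to0$. Rescale to $z=0$ and $r=1$. Let $\mathcal Z_\infty$ be the Hausdorff limit of $\mathcal Z\cap B_1$. If $\mathcal H^s(\mathcal Z_\infty)=0$, a finite cover of $\mathcal Z_\infty$ gives a contradiction.

The limit flow is self-similar about each point of $\mathcal Z_\infty$. So we may assume it is the horizontal plane with multiplicity $Q$. Then $\delta=\tilde\omega(0,1)\to0$, and $\omega(0,K)\le\delta K^p$ for $K\ge1$.

For fixed $K$, nearly optimal solutions $g_K$ tend smoothly to zero in the interior. By (4.8), $\pi_\#((y-g_K)\mu_t)/(Q\delta)$ converges to a caloric function $v_K$ bounded by $CK^p$. This function is smooth up to $t=0$, and $g_K+\delta v_K$ solves the equation up to $o(\delta)$. Correct it by (S2).

For different $K$, the resulting solutions differ by $o(\delta)$ on interior subsets. Indeed, by (S4) and (S1) their differences are $O(\delta)$ in every $C^j$, and they are $o(\delta)$ weakly. Diagonalising, we obtain exact references $g\to0$ such that
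$$\limsup\ \sup_{\mathcal Q_K^-}d/\delta\le CK^p\quad(K\ge1),\qquad\pi_\#(u\mu_t)\,dt/\delta\rightharpoonup0.\tag{6.1}$$

Pass to the limit in $\delta^{-2}\mathsf e_t\,dt$, and in the measures $\delta^{-2}\,\xi\cdot\xi'\,\mu_tdt$ for $\xi,\xi'\in\{u,w,u_{e_i}\}$. We keep the same notation for the limits. They are measures on $\mathbb R^m\times(-\infty,0)$ that satisfy the Cauchy–Schwarz inequality, and satisfy (R1)–(R6) without error.

By (4.4) they grow polynomially in $|x|$ and $1/\tau$, so Gaussian test functions are allowed. The measure $d^2$ has locally bounded density.

Suppose the limit $d^2$ vanishes. Then (4.2) gives $\omega(0,K)=o(\delta)$ for all $K$. Hence, for fixed $\theta$, eventually $\tilde\omega(z',\theta)\le(3\theta)^p\delta$ for all $z'\in B_1$. A cover by $C\theta^{-m}$ balls of small radius $\theta$ gives a contradiction. So assume $d^2\not\equiv0$. We prove that $\mathcal H^s(\mathcal Z_\infty)=0$.

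For a centre $x_0$, put $G=G_\tau(x-x_0)$ and $Z=w-u_{x-x_0}/(2\tau)$, and define
$$H=\int d^2G,\qquad E=4\tau\,\mathsf e_t(G),\qquad W_\lambda=\tau^{-\lambda}(E-\lambda H).$$
Use (R1)–(R3), and (4.10) with $\phi=\tau^{1-\lambda}G$. In distributions,
$$\tau\partial_\tau H=-2\tau\!\int u\cdot Z\,G=2\tau\!\int\gamma^2G,\qquad\tau\partial_\tau W_\lambda\ge\tau^{-\lambda}\!\int|2\tau Z+\lambda u|^2G\quad(\lambda\ge1).\tag{6.2}$$

*Step 2: $E\ge H$ for $x_0\in\mathcal Z_\infty$.* This is a parabolic form of the Hardt–Simon inequality [HS]. It needs an argument because the curvature of the reference may be much larger than $\delta$.

Return to the sequence, and take points of $\mathcal Z$ tending to $x_0$. Translate the reference by a normal vector $\mathbf b=O(\delta)$ so that it passes through the point. Use coordinates centred there, with horizontal tangent plane. Let $\kappa\to0$, with $\kappa\ge\delta^{1/4}$, bound the derivatives of the reference on $\mathcal Q_4^-$.

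Put $a(r)=r^{-1}\sup_{\mathcal Q_r^-}d$. Let $r_*\ge0$ be least such that $a(r)\le\kappa^{1/2}r^{3/4}$ on $(r_*,1]$. Then $r_*\le C\sqrt\delta$, and equality holds at $r_*$ if $r_*>0$. Define
$$\mathcal K=\delta+\sup_{r_*<r\le1}r^{1/8}a(r),\qquad\bar a(r)=\min\{\kappa^{1/2}r^{3/4},\ \mathcal Kr^{-1/8}\}.$$
We claim that $\mathcal K\le C\delta$.

Run the derivation of (4.10) with $\Gamma=1/\tau$ and with $\phi$ equal to $G_\tau(x)$ times a cutoff between $B_1$ and $B_2$. Treat $F$ and $\nabla^2f-I/(2\tau)$ as errors.

Consider times $\tau\simeq r^2$ with $r>r_*$, and a cell of size $r/10$ at distance $Lr$ from the axis. Its relative height is at most $C(1+L)^2\bar a$.

- If $L\le\bar a^{-1/8}$, Proposition 4.2 applies. The multiplicity is $Q$ near the axis, because the Gaussian ratios are $Q+o(1)$. It passes to the cell by chaining at scale $\bar a^{1/2}r$. We do not use (R6). Step 1 of that proof then bounds the relative error by a polynomial in $L$ times $\kappa r+\bar a$.
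- The other cells contribute $O(\bar a^3)$, by the Gaussian factor, the area bounds and the bound on $\iint|h|^2$ from (1.1).

So the total error from this dyadic range of times is at most
$$C(\kappa r+\bar a)\bar a^2+C\delta^2e^{-c/r^2}\le C\kappa^{1/2}r^{1/2}\mathcal K^2+C\delta^2e^{-c/r^2}.\tag{6.3}$$

Let $[W]_r$ be a fixed smooth average of $W$ over $r^2\le\tau\le2r^2$. Since the density is $Q$, monotonicity shows that the cut-off ambient Gaussian has integral at least $Q-Ce^{-c/\tau}$. Expand it using
$$|z|^2\ge|\pi\mathbf p|^2+d^2-C\kappa(|x|^2+\tau)d,\qquad\int_{\Sigma_t}\phi\le1+C\kappa^2\tau.$$
This gives $[W]_r\ge-C(\bar a^4+\kappa r\bar a+\kappa^2r^2+e^{-c/r^2})$. If $r_*=0$, the right side tends to zero with $r$. If $r_*>0$, then $\mathcal K^2\ge\kappa r_*^{7/4}$, so it is $-o(\mathcal K^2)$ at $r_*$. Also $[W]_1\le C\delta^2$ by (4.4). Summing (6.3), we obtain
$$[W]_r\ge-o(\mathcal K^2)-C\delta^2e^{-c/r^2},\qquad\Big\langle\chi\phi\Big|Z+\frac u{2\tau}\Big|^2\Big\rangle\le C\delta^2+o(\mathcal K^2),\tag{6.4}$$
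where $\chi$ is the time cutoff between the scales $r_*$ and $1$.

Let $B=\tau^{-1}\int d^2\phi$, so that $B\le C\mathcal K^2\tau^{-1/8}$. By (R1) and (R2), up to the errors (6.3),
$$\partial_tB=\frac2\tau\int u\cdot\Big(Z+\frac u{2\tau}\Big)\phi.$$
Cauchy–Schwarz and (6.4) give $r^{1/4}[B]_r\le C\mathcal K\delta+o(\mathcal K^2)$. Cauchy–Schwarz in (4.3) gives
$$a(r)^2\le C[B]_{2r}^{1/2}\,\mathcal Kr^{-1/8}+C\delta^2\qquad(r_*<r\le\tfrac18).$$
Therefore $\mathcal K^2\le C\mathcal K(\mathcal K\delta+o(\mathcal K^2))^{1/2}$, which proves the claim.

In particular $d\le C\delta r^{7/8}$ on $\mathcal Q_r^-$ for each fixed $r$. By the vanishing mean in (6.1), $\mathbf b=o(\delta)$. So the translation does not change the limits of the quadratic quantities.

Nor does it change the limit of the excess. With $\Phi=\phi(1+u\cdot\mathbf H)$, the translation changes $\mathsf e[\phi]$ by $-\mathbf b\cdot\langle\nabla\Phi\rangle+O(|\mathbf b|^2)$. Moreover $\langle\nabla\Phi\rangle=Q\iint_\Sigma(\nabla\phi+\phi\mathbf H)+O(\delta)=O(\delta)$.

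Divide (6.4) by $\delta^2$ and pass to the limit. We get $[W_1]_r\ge-Ce^{-c/r^2}$. Since $W_1$ is nondecreasing in $\tau$, it follows that $W_1\ge0$.

*Step 3: frequency.* For $x_0\in\mathcal Z_\infty$, let $\mathcal N=E/H\ge1$, a version of Poon's frequency [P]. Choose $\tau_0$ with $H(\tau_0)>0$, and let $\lambda\ge\mathcal N(\tau_0)$. By (6.2),
$$-\lambda\tau^{-\lambda}H\le W_\lambda\le0\quad\text{for }\tau\le\tau_0.$$
Integrate (6.2) over $[\tau/2,\tau]$, and apply Cauchy–Schwarz to the derivative of $\tau^{-\lambda}H$. This gives $H(\tau)\le C_\lambda H(\tau/2)$. So $H>0$, and $\mathcal N$ is nondecreasing in $\tau$.

Consequently $\mathcal Z_\infty$ is a countable union of sets $S$ on which $\lambda\le\mathcal N\le\lambda+\eta'$ for all $\tau\le\tau_0$. Here $\eta'$ may be taken as small as we like in terms of $\epsilon(s)$ and an upper bound for $\lambda$. We show that each $S$ satisfies (†).

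If not, after scaling there are points $x_0,\dots,x_m\in S$ in a ball of radius $1$ which are affinely independent, with a bound depending only on $\epsilon(s)$. We may assume $\tau_0\ge2$. Label and normalise so that $H(2)$ is largest at $x_0$, and equals $1$ there. By (6.2),
$$\int_1^2\!\!\int|2\tau Z_{x_i}+\lambda u|^2\,G_\tau(x-x_i)\le C\eta'\qquad(0\le i\le m).$$
Since $2\tau(Z_{x_i}-Z_{x_0})=u_{x_i-x_0}$, this gives $\int_1^2\int_{B_{2L}(x_0)}\gamma^2\le C_L\eta'$ for each $L$. Now use (R3) with a cutoff times $G$. It gives
$$\int_1^2\!\!\int_{B_L(x_0)}d^2G\le C_L\sqrt{\eta'}.$$
By (R2) and (6.2), $\int_1^2\int|x-x_0|^2d^2G\le C$. Hence
$$\int_1^2H\,d\tau\le C_L\sqrt{\eta'}+CL^{-2}.$$
Choosing $L$ large and then $\eta'$ small contradicts the doubling of $H$.

Thus $\mathcal H^s(\mathcal Z_\infty)=0$. This proves Lemma 6.2, and with it Theorem A. ∎

## 7. Proof of Theorem B

We use a nonlinear version of Tychonoff's example. We solve $g_{xx}=(1+g_x^2)g_t$ as a power series in one variable $x$, with data $g(0,t)=\psi(t)$ and $g_x(0,t)=0$.

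Let $F''(\xi)=\sum_{j\ge0}\xi^j/(j+1)^2$, with $F(0)=F'(0)=1$. Coefficientwise, both $(F'')^2$ and $F'$ are bounded by $CF''$. So for small $\theta>0$ we have $\theta(1+F'^2)F''\le F''$ coefficientwise.

Bounds of the form
$$|\partial_x^j\partial_t^lg(0,t)|\le\theta^lF^{(j+2l)}(0)\tag{7.1}$$
pass to products, with the majorants multiplied. This is because $(1+\xi)^j(1+\xi^2)^l\le(1+\xi)^{j+2l}$ coefficientwise. So if (7.1) holds for $j=0$, the equation gives it for all $j$ by induction. The series then converges with all derivatives for $|x|<1$.

Let $K\subset(0,1)$ be a Cantor set of positive measure. On each complementary interval in $(0,1)$ choose a nonzero bump function of Gevrey class $3/2$. A sum $\psi$ of sufficiently small multiples of these satisfies (7.1) for $j=0$.

All derivatives of $\psi$ vanish on $K$, so $g(\cdot,t)\equiv0$ for $t\in K$. At times arbitrarily close to any $t\in K$, the function $g$ is analytic in $x$ and not identically zero.

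Let $\mu_t$ be the sum of the area measures of the horizontal plane and of the graph $y=(g(x_1,t),0,\dots,0)$. This is an integral Brakke flow. For $t\in K$, every space-time neighbourhood of a point of $M_t$ contains a piece of the static plane and also support points off that plane. So the support is not a manifold there. ∎
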